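\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\define}[1]{\textbf{#1}}

\title[Undecidability via tree-valued functionals]{Undecidability for cellular automata via tree-valued metric functionals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use metric functionals with values in a free group to encode computations on general finitely presented groups.
We prove that such a group has a decidable finite tiling problem if and only if it is virtually free.
It follows that surjectivity and pre-injectivity of cellular automata are undecidable on every finitely presented non-amenable group which is not virtually free.
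For surjectivity, a second argument removes the assumption of finite presentation.
\end{abstract}

\maketitle

\section{Introduction}

Kari's theorem \cite{Kari} states that no algorithm can tell whether a cellular automaton on $\Z^2$ is surjective.
Its proof has two steps.
The first is the undecidability of the \emph{finite tiling problem}, which asks whether given local rules allow a finite island of tiles in a blank sea.
The second turns the rules into an automaton which loses information exactly on such islands.

On $\Z$ surjectivity is decidable \cite{AP}, and Muller and Schupp \cite{MS} extended this to all virtually free groups.
This raises the question of whether it is decidable on any other group; see the survey \cite{CCFS}.
Kuske and Lohrey \cite{KL} showed that the method of Muller and Schupp goes no further, since every other finitely generated group has an undecidable monadic second-order theory.
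That does not settle any particular problem expressible in the theory.
Indeed, Bartholdi and Salo \cite{BS} found a group which is not virtually free and has a decidable snake tiling problem.

Most work in this direction concerns the domino problem, which Ballier and Stein \cite{BaSt} conjectured to be decidable only on virtually free groups.
They verified this for polynomial growth, and it also holds for surface groups \cite{ABM} and hyperbolic groups \cite{Bar23}.
In the hyperbolic plane, Margenstern proved that the finite tiling problem \cite{Mar08} and injectivity of cellular automata \cite{Mar09} are undecidable.
Closest to our subject is the recent work of Barbieri and Bitar \cite{BB}.
They prove undecidability of problems about cellular automata and tilings on groups which have an undecidable domino problem and admit a strongly space-filling directed tileset.
We will need neither hypothesis.

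The usual way to prove such results is to find something resembling a plane inside the group, and to compute there.
No such structure is known to exist in a general finitely presented group.
Our substitute has parallels in the work of Ron-George and Yadin \cite{RY} on virtual homomorphisms, which rests on two principles.
One, which they attribute to Karlsson, is that a metric functional fixed by a subgroup restricts to a homomorphism on it.
The other is that useful functionals can be manufactured, by rescaling distances and combining them with a maximum.

We use functionals with values in a free group.
On a finitely presented group, local rules can force a labelling of the edges to be the derivative of a functional, and the first principle extends this to groups of type $FP_2$ (Lemma \ref{lem:integrate}).
The word read along any closed loop is then trivial.
A formula resembling the second principle shows that any trivial word can be written along a geodesic segment by a functional supported in a ball (Lemma \ref{lem:construction}).
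If the group is not virtually free, such a segment can be closed up to a loop outside the ball.
Two functionals on one loop are enough to encode an undecidable problem.

In summary, let $G$ be a finitely generated group which is not virtually free.
\begin{itemize}
\item If $G$ is finitely presented, then the finite tiling problem is undecidable on $G$, and so are pre-injectivity and surjectivity of cellular automata $A^G\to B^G$ (Theorems \ref{thm:tiling} and \ref{thm:main}).
\item Surjectivity is undecidable even if $G$ is not finitely presented (Theorem \ref{thm:eden}). This uses a separate argument, based on graph minors.
\item If $G$ is non-amenable, all of this holds for automata with $A=B$.
\end{itemize}
Thus the question on surjectivity is answered for all groups when two alphabets are allowed, and for all non-amenable groups in the classical setting of one alphabet.
We do not settle the case of one alphabet on amenable groups, and we prove nothing about injectivity or the domino problem.

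\section{Background}

\subsection{Tree-valued functionals}

Throughout, $G$ is a group generated by a finite set $S$, which we regard as a set of letters closed under formal inversion.
The Cayley graph joins $g$ to $gs$ for $s\in S$.
Its metric is $d$, and $B(g,r)$ is the closed ball.
We write $\F$ for the free group of rank $2$, and $|u|$ for the length of the reduced word $u\in\F$.

The metric functionals of $(G,d)$ are the pointwise limits of the Busemann functions $b_x(y)=d(x,y)-d(x,1)$.
The group acts on them by $x.h(y)=h(x^{-1}y)-h(x^{-1})$; see \cite{RY}.
This formula makes sense with values in any group $\Lambda$.
A \define{$\Lambda$-valued functional} on a group $\Gamma$ is a map $h:\Gamma\to\Lambda$ with $h(1)=1$, and $\Gamma$ acts on these by
$$ x.h(y)=h(x^{-1})^{-1}h(x^{-1}y). $$
If a subgroup $N\le\Gamma$ fixes $h$, then
\begin{equation}\label{eq:hom}
h(xy)=h(x)h(y)\qquad\text{for all } x\in N,\ y\in\Gamma .
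\end{equation}
In view of \eqref{eq:hom}, the hypothesis that we need is the following.

\begin{definition}\label{dfn:wfp}
We call $G$ \define{weakly finitely presented} if $G\cong\Gamma/N$, where $\Gamma$ is finitely presented and $N$ has no non-trivial homomorphism to $\Z$.
\end{definition}

Finitely presented groups qualify, with $N=\{1\}$.
So do groups of type $FP_2$, for which $N$ can be chosen perfect \cite{BiSt}.

\subsection{Finite tilings}

A \define{rule} consists of a finite alphabet $A$ with a \define{blank} symbol $0$, a finite set $W$ of words over $S$, and a set $\mathcal L\subset A^W$ containing the constant pattern $0$.
A configuration $c\in A^G$ \define{obeys the rule at $g$} if $(c(gw))_{w\in W}\in\mathcal L$.

\begin{definition}
A \define{finite tiling} is a configuration $c$ which obeys the rule everywhere, and whose support $\{g: c(g)\ne0\}$ is finite and non-empty.
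The \define{finite tiling problem} on $G$ asks whether a given rule has a finite tiling.
\end{definition}

\begin{theorem}\label{thm:tiling}
Let $G$ be weakly finitely presented.
The finite tiling problem on $G$ is decidable if and only if $G$ is virtually free.
\end{theorem}

We prove this in Section \ref{scn:tiling}.
Finite groups count as virtually free.
The decidability of the problems considered here does not depend on $S$, since words can be translated between generating sets.

\subsection{Cellular automata}

Let $A,B$ be finite alphabets.
A \define{cellular automaton} is a map $\Theta:A^G\to B^G$ of the form $\Theta(x)(g)=\theta\big((x(gw))_{w\in W}\big)$.
It is specified by a finite set of words $W$ and a map $\theta:A^W\to B$.
It is \define{pre-injective} if distinct configurations which differ in only finitely many places have distinct images.
A configuration outside its image is a \define{Garden of Eden}.

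When $A=B$, surjectivity and pre-injectivity are equivalent on amenable groups \cite{CMS}.
On non-amenable groups neither implies the other \cite{Bar10,Bar19}, so there are two problems to consider.
Our main result treats both.

\begin{theorem}\label{thm:main}
For a weakly finitely presented group $G$, these conditions are equivalent:
\begin{itemize}
\item $G$ is virtually free.
\item Pre-injectivity of cellular automata $A^G\to B^G$ is decidable.
\item Surjectivity of cellular automata $A^G\to B^G$ is decidable.
\end{itemize}
If $G$ is non-amenable, the same holds when only automata with $A=B$ are considered.
\end{theorem}

For surjectivity, the hypothesis on the presentation can be dropped.

\begin{theorem}\label{thm:eden}
Let $G$ be any finitely generated group.
Surjectivity of cellular automata $A^G\to B^G$ is decidable if and only if $G$ is virtually free.
If $G$ is non-amenable, the same holds when only automata with $A=B$ are considered.
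\end{theorem}

These theorems are proved in Sections \ref{scn:automata} and \ref{scn:eden} respectively.

\subsection{Virtually free groups}\label{scn:vfree}

The decidable half of all three theorems is essentially due to Muller and Schupp \cite{MS}.
We recall the reason.
If $H\le G$ is free of finite index, a configuration on $G$ is coded by a finite tuple of subsets of $H$.
Right multiplication by a generator of $G$ is described by finitely many right multiplications in $H$.
So our three properties become monadic second-order statements about the rooted tree of reduced words of $H$, in which finiteness of a set is definable.
Such statements are decidable by Rabin's theorem \cite{Rabin}.

For the other half we quote two facts about a finitely generated group $G$ which is not virtually free.
\begin{itemize}
\item[(V1)] For every $\Delta>0$ there are points $x,y$ in the Cayley graph, viewed as a geodesic space, such that for every midpoint $m$ of $x$ and $y$, some path from $x$ to $y$ stays at distance at least $\Delta$ from $m$.
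\item[(V2)] Every finite square grid is a minor of the Cayley graph.
\end{itemize}
The first is Manning's bottleneck criterion \cite[Theorem 4.6]{Manning}, combined with the fact that a group quasi-isometric to a tree is virtually free (see \cite{Antolin}).
For the second, the Cayley graph has infinite tree-width \cite{KL}.
So its finite subgraphs have unbounded tree-width \cite{KT}, and the grid theorem \cite{RS} applies.

\subsection{Two undecidable problems}

Our reductions start from the following results.

\begin{theorem}[Bell and Potapov \cite{BP}]\label{thm:BP}
It is undecidable, given a finite set $P\subset\F\times\F$, whether there are $n\ge1$ and $p_1,\dots,p_n\in P$ with $p_1\cdots p_n=(1,1)$.
\end{theorem}

A \define{Wang tile} is a square with coloured sides.
Adjacent tiles must agree on their common side.

\begin{theorem}[Gurevich and Koryakov \cite{GK}]\label{thm:GK}
It is undecidable whether a given finite set of Wang tiles can tile the torus $(\Z/m\Z)^2$ for some $m\ge1$.
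\end{theorem}

\subsection{Open questions}

\begin{ques}
Is there a finitely generated amenable group, not virtually cyclic, on which surjectivity of cellular automata $A^G\to A^G$ is decidable?
\end{ques}

By Kari's theorem such a group cannot contain $\Z^2$, since an automaton on a subgroup can be run on each coset separately.

\begin{ques}
Does Theorem \ref{thm:tiling} hold for all finitely generated groups?
\end{ques}

\begin{ques}
Is injectivity of cellular automata undecidable on every finitely presented group which is not virtually free?
\end{ques}

Our proof uses finiteness of the support to know that a certain path closes up.
A witness to non-injectivity may be infinite, so the last question needs a further idea.

\section{Functionals and finite tilings}

\subsection{Fixed functionals and homomorphisms}\label{scn:fixed}

Let $G=\Gamma/N$ be as in Definition \ref{dfn:wfp}, with quotient map $\pi$.
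Take $S$ to be the generators of a finite presentation of $\Gamma$, together with their inverses.
Let $R$ consist of the relators of this presentation and the words $ss^{-1}$ for $s\in S$.

For a map $\delta:G\times S\to\Lambda$ and a word $w=s_1\cdots s_n$, put
$$ \delta(g,w)=\delta(g,s_1)\,\delta(gs_1,s_2)\cdots\delta(gs_1\cdots s_{n-1},s_n). $$
Call $\delta$ \define{closed} if $\delta(g,w)=1$ for all $g\in G$ and $w\in R$.
This is a local condition.
For $N=\{1\}$, the next lemma is the principle behind Cohen's derivative subshifts \cite[Section 3]{Cohen}, which generalize a construction of Gromov.
Group-valued invariants of tilings go back to Conway and Lagarias \cite{CL}.

\begin{lemma}\label{lem:integrate}
Let $\Lambda$ be a direct product of finitely many free groups, and let $\delta$ be closed.
Then there is $f:G\to\Lambda$ with $\delta(g,s)=f(g)^{-1}f(gs)$ for all $g\in G$ and $s\in S$.
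\end{lemma}

\begin{proof}
Inserting a word of $R$ into $w$, or deleting one, does not change $\delta(1,w)$.
So $h(w)=\delta(1,w)$ defines a $\Lambda$-valued functional on $\Gamma$, and
$$ h(y)^{-1}h(ys)=\delta(\pi(y),s)\qquad\text{for all } y\in\Gamma,\ s\in S. $$
These equations determine $h$ among functionals.
For $x\in N$ the functional $x.h$ satisfies them too, because $\pi(x^{-1}y)=\pi(y)$.
Hence $N$ fixes $h$, and by \eqref{eq:hom} the restriction of $h$ to $N$ is a homomorphism.

The projection of $h(N)$ to any factor of $\Lambda$ is a free group.
If it were non-trivial, $N$ would map onto $\Z$.
So $h(N)=\{1\}$, and \eqref{eq:hom} shows that $h=f\circ\pi$ for some $f:G\to\Lambda$.
\end{proof}

\subsection{Functional construction}

We now build $\F$-valued functions from the Busemann functions of the rescaled metric $M\cdot d$.
The formula is a version of McShane's extension \cite{McShane}, with the maximum taken in the prefix order.

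\begin{lemma}\label{lem:construction}
Let $x_0,\dots,x_m\in G$ and $u_0,\dots,u_m\in\F$.
Let $M\ge1$ be an integer such that $|u_i^{-1}u_j|\le M d(x_i,x_j)$ for all $i,j$.
Then there is $f:G\to\F$ such that:
\begin{enumerate}
\item $|f(y)|=\max\big\{0,\ \max_i\,(|u_i|-Md(x_i,y))\big\}$ for all $y\in G$.
\item $f(x_j)=u_j$ for all $j$.
\item $|f(y)^{-1}f(ys)|\le 2M$ for all $y\in G$ and $s\in S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u[k]$ for the reduced word $u$ with its last $k$ letters removed, so that $u[k]=1$ if $k\ge|u|$.
Put $v_i(y)=u_i[Md(x_i,y)]$.

We claim that for all $i,j$, one of $v_i(y),v_j(y)$ is a prefix of the other.
Let $\ell$ be the length of the longest common prefix of $u_i$ and $u_j$.
Then
$$ |u_i|+|u_j|-2\ell=|u_i^{-1}u_j|\le Md(x_i,y)+Md(x_j,y). $$
After exchanging $i$ and $j$ if necessary, $|u_i|-Md(x_i,y)\le\ell$.
Both $v_i(y)$ and $v_j(y)$ are then prefixes of $u_j$, which proves the claim.

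Let $f(y)$ be the longest of the words $v_i(y)$.
Then (1) holds, and every $v_i(y)$ is a prefix of $f(y)$.

For (2), note that $u_j=v_j(x_j)$ is a prefix of $f(x_j)$.
Also $|f(x_j)|\le|u_j|$, since $|u_i|-Md(x_i,x_j)\le|u_i|-|u_i^{-1}u_j|\le|u_j|$ for all $i$.

For (3), let $y'=ys$ and choose $i$ with $f(y)=v_i(y)$.
As $d(x_i,y')\le d(x_i,y)+1$, the word $f(y)[M]$ is a prefix of $v_i(y')$, and hence of $f(y')$.
Symmetrically, $f(y')[M]$ is a prefix of $f(y)$.
So each of $f(y),f(y')$ has at most $M$ letters beyond their longest common prefix.
\end{proof}

\begin{lemma}\label{lem:detour}
Suppose that $G$ is not virtually free.
For every $n\ge1$ there are a geodesic $x_0,\dots,x_{2n}$ in the Cayley graph and a simple path from $x_{2n}$ to $x_0$ which stays at distance at least $n$ from $x_n$.
\end{lemma}

\begin{proof}
Take $x,y$ from (V1) with $\Delta=n+1$.
Join them by a geodesic $\gamma$ with midpoint $m$, and by a path $\eta$ staying at distance at least $n+1$ from $m$.
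In particular $d(x,m)=d(y,m)\ge n+1$.
So $\gamma$ contains consecutive vertices $x_0,\dots,x_{2n}$ with $d(x_n,m)\le\frac12$.
The two remaining parts of $\gamma$, together with $\eta$, connect $x_{2n}$ to $x_0$ at distance at least $n$ from $x_n$.
An arc from $x_{2n}$ to $x_0$ inside their union is the required path.
\end{proof}

\subsection{Finite tilings}\label{scn:tiling}

\begin{proof}[Proof of Theorem \ref{thm:tiling}]
By Section \ref{scn:vfree} we may assume that $G$ is not virtually free.
Take $S$ and $R$ as in Section \ref{scn:fixed}.
Given a finite set $P\subset\F\times\F$, we compute a rule which has a finite tiling if and only if some non-empty product of elements of $P$ is trivial.
By Theorem \ref{thm:BP} this suffices.

{\bf Step I.} \emph{The rule.}
Let $M\ge1$ bound the lengths of both coordinates of all elements of $P$.
Let $\Lambda=\F\times\F\times\Z$.
A non-blank symbol at $g$ records the following data:
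\begin{itemize}
\item For each $s\in S$, an element $\delta(g,s)=(u,v,k)\in\Lambda$ with $|u|,|v|\le2M$ and $|k|\le1$.
\item Optionally, a \define{pointer}, which is a letter of $S$.
\item Optionally, and only if there is a pointer, a \define{label}, which is an element of $P$.
\end{itemize}
The blank is one further symbol.
At a blank vertex $g$ there is no pointer or label, and $\delta(g,s)$ is trivial for all $s$.
We impose four local conditions.
\begin{itemize}
\item[(R1)] $\delta$ is closed.
\item[(R2)] If $g$ has pointer $s$, then $gs$ has a pointer, and there is $t\in S$ such that $gt^{-1}$ has pointer $t$.
\item[(R3)] If $g$ has pointer $s$, then the $\F\times\F$ part of $\delta(g,s)$ equals the label of $g$, or $(1,1)$ if $g$ has no label.
\item[(R4)] If $g$ is non-blank and has no label, then there is $s\in S$ such that $gs$ is non-blank and the $\Z$ part of $\delta(g,s)$ is $-1$.
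\end{itemize}
The blank configuration satisfies these conditions, so they form a rule.

{\bf Step II.} \emph{A finite tiling gives a trivial product.}
Let $c$ be a finite tiling.
By (R1) and Lemma \ref{lem:integrate}, there are $f:G\to\F\times\F$ and $b:G\to\Z$ with
\begin{equation}\label{eq:derivative}
\delta(g,s)=\big(f(g)^{-1}f(gs),\ b(gs)-b(g)\big).
\end{equation}
Let $g_0$ minimize $b$ on the support of $c$.
By (R4) it has a label, and hence a pointer.

By (R2), following pointers maps the finite set of vertices with a pointer onto itself.
This map is therefore a permutation, and $g_0$ lies on a cycle $g_0,g_1,\dots,g_\ell=g_0$ of it.
By (R3), the product of the labels along this cycle is
$$ f(g_0)^{-1}f(g_1)\cdot f(g_1)^{-1}f(g_2)\cdots f(g_{\ell-1})^{-1}f(g_\ell)=(1,1). $$
This product is non-empty, since $g_0$ has a label.

{\bf Step III.} \emph{A trivial product gives a finite tiling.}
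Writing the product twice, we may assume that it is $p_1\cdots p_{2n}=(1,1)$.
Put $u_i=p_1\cdots p_i$ for $0\le i\le 2n$.
Both coordinates of $u_i^{-1}u_j$ have length at most $M|i-j|$.
Since $u_0=u_{2n}=(1,1)$, both coordinates of $u_i$ have length at most $M\min\{i,2n-i\}$.

Take a geodesic $x_0,\dots,x_{2n}$ and a return path from Lemma \ref{lem:detour}.
Their union is a simple cycle, as $x_1,\dots,x_{2n-1}$ are at distance less than $n$ from $x_n$.
Apply Lemma \ref{lem:construction} in each coordinate to get $f:G\to\F\times\F$ with $f(x_i)=u_i$.
A vertex $y$ of the return path satisfies
$$ d(x_i,y)\ge n-|n-i|=\min\{i,2n-i\}\qquad\text{for all } i. $$
So $f(y)=(1,1)$, by Lemma \ref{lem:construction}(1).
The same formula shows that $f=(1,1)$ outside a finite set.
Choose $\rho$ such that $B(x_0,\rho-1)$ contains this set and the cycle.

Let $b(y)=\min\{d(x_0,y),\rho\}$, and define $\delta$ by \eqref{eq:derivative}.
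By Lemma \ref{lem:construction}(3), its values lie in the permitted range.
They are trivial when $g\notin B(x_0,\rho)$, and we let exactly these vertices be blank.
Place pointers around the cycle, and give $x_{i-1}$ the label $p_i$ for $1\le i\le 2n$.

Conditions (R1) and (R2) are clear.
Condition (R3) holds because $u_{i-1}^{-1}u_i=p_i$ and $f$ is constant on the return path.
Condition (R4) holds because $x_0$ has a label, and every other vertex of $B(x_0,\rho)$ has a neighbour closer to $x_0$.
\end{proof}

\section{From tilings to cellular automata}\label{scn:automata}

\subsection{Changing the alphabet}

The next lemma is our only use of non-amenability.
The construction is Bartholdi's \cite{Bar19}.
We include a proof, since we need an arbitrary compression ratio and an effective statement.

\begin{lemma}\label{lem:compress}
Let $G$ be non-amenable.
Given $k\ge1$, one can compute a non-zero finite vector space $U$, a pre-injective linear cellular automaton $\Phi:(U^k)^G\to U^G$, and a surjective cellular automaton $\Phi^*:U^G\to(U^k)^G$.
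\end{lemma}

\begin{proof}
By F{\o}lner's criterion, we may fix a finite set $E\subset G$ with $|DE|\ge2|D|$ for all finite $D\subset G$.
Choose $j$ so that $m=|E|^j$ satisfies $2^j\ge k\sum_{a=1}^m\frac1a$.
This is possible because the sum is at most $1+j\log|E|$.
List the products of $j$ elements of $E$, with repetitions, as $g_1,\dots,g_m$.

Let $X_1,\dots,X_n$ be a list of the non-empty subsets of $\{1,\dots,m\}$, in which a set $X$ appears $(|X|-1)!\,(m-|X|)!$ times.
Then $n=m!\sum_{a=1}^m\frac1a$.
For $i\in I\subset\{1,\dots,m\}$ we have
\begin{equation}\label{eq:count}
\#\{t: X_t\cap I=\{i\}\}=m!/|I|.
\end{equation}
Indeed, both sides count the orderings of $\{1,\dots,m\}$ in which $i$ precedes the rest of $I$.
On the left they are sorted by the initial segment ending at $i$.

Let $K$ be a finite prime field with more than $nm$ elements, and let $U=K^n$.
Identify $U^k$ with the polynomials over $K$ of degree less than $kn$.
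For $t\le n$ and $i\le m$, let $\lambda_{t,i}:U^k\to K$ be evaluations at $nm$ distinct points.
Define the $t$-th coordinate of $\Phi(x)(g)$ by
$$ \Phi(x)(g)_t=\sum_{i\in X_t}\lambda_{t,i}\big(x(gg_i^{-1})\big). $$

Suppose that $\Phi(x)=0$, where $x$ has finite non-empty support $D$.
Put $I(g)=\{i: gg_i^{-1}\in D\}$.
Then
$$ \sum_{y\in D}\sum_{i=1}^m\frac1{|I(yg_i)|}=|DE^j|\ge2^j|D|, $$
so the inner sum is at least $2^j$ for some $y\in D$.
Whenever $X_t\cap I(yg_i)=\{i\}$, we have $\lambda_{t,i}(x(y))=\Phi(x)(yg_i)_t=0$.
By \eqref{eq:count}, this happens for at least $2^jm!\ge kn$ pairs $(t,i)$.
So the polynomial $x(y)$ is zero, contradicting $y\in D$.

Thus $\Phi$ is injective on finitely supported configurations, which by linearity is pre-injectivity.
The dual of a space of finitely supported configurations is the space of all configurations, and the dual of an injective linear map is surjective.
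The dual map $\Phi^*$ is given by the transposed coefficients, so it is a cellular automaton.
\end{proof}

\subsection{Pre-injectivity and surjectivity}

As in \cite{Kari}, we put a linear layer over a static layer of tiles.
Kari's layer runs along a path which must visit the entire island.
We instead impose equations between all nearby vertices, and then use Lemma \ref{lem:compress} to reduce their number.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section \ref{scn:vfree} and Theorem \ref{thm:tiling}, it suffices to reduce the finite tiling problem to each of the two problems.
Consider a rule with alphabet $A$, whose words have length at most $r$.
Let $V$ be the set of words of length at most $2r$, and let $k=|V|$.
If $G$ is non-amenable, take $U$ and $\Phi$ from Lemma \ref{lem:compress}.
Otherwise let $U=\Z/2\Z$.

Let $c\in A^G$ be any configuration.
Call $g$ \define{good} if $c(g)\ne0$ and $c$ obeys the rule at every point of $B(g,r)$.
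Define a linear map $L_c:U^G\to(U^V)^G$ by
$$ L_c(x)(g)_v=\begin{cases}
x(g) & \text{if $g$ is not good},\\
x(g)-x(gv) & \text{if $g$ is good and } c(gv)\ne0,\\
0 & \text{if $g$ is good and } c(gv)=0.
\end{cases} $$

We claim that there is a finite tiling if and only if $L_c(x)=0$ for some $c$ and some finitely supported $x\ne0$.
If $c$ is a finite tiling, let $x$ be a non-zero constant on the support of $c$, and zero elsewhere.
Then $L_c(x)=0$.

Conversely, suppose that $L_c(x)=0$, where $x$ has finite non-empty support $D$.
Every point of $D$ is good, and every non-blank point within distance $2r$ of $D$ belongs to $D$.
Let $c'$ equal $c$ on $D$ and be blank elsewhere, and let $y\in G$.
If $B(y,r)$ misses $D$, then $c'$ is blank on it.
If $B(y,r)$ contains a point $g\in D$, then $c'=c$ on $B(y,r)$, and $c$ obeys the rule at $y$ because $g$ is good.
In both cases $c'$ obeys the rule at $y$.
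So $c'$ is a finite tiling, and the claim follows.

The maps
$$ (c,x)\mapsto(c,L_c(x))\qquad\text{and}\qquad(c,z)\mapsto(c,L_c^*(z)) $$
are cellular automata computable from the rule, where $L_c^*$ is the transpose of $L_c$.
The first is pre-injective if and only if every $L_c$ is injective on finitely supported configurations.
By duality, the second is surjective under exactly the same condition.
By the claim, this condition says that there is no finite tiling.

If $G$ is non-amenable, replace $L_c$ by $\Phi\circ L_c$, which has the same finitely supported kernel.
Both automata then map $(A\times U)^G$ to itself.
\end{proof}

\section{Gardens of Eden without a finite presentation}\label{scn:eden}

Without Lemma \ref{lem:integrate}, we have no local way to verify a long computation.
For surjectivity, however, it is enough that a preimage can exhibit a fault in any incorrect one.
As in \cite{KL}, we draw grids in the Cayley graph using (V2).
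A parity condition will force the preimage to exhibit a fault.

\begin{proof}[Proof of Theorem \ref{thm:eden}]
By Section \ref{scn:vfree} we may assume that $G$ is not virtually free.
Given a finite set $T$ of Wang tiles, we compute an automaton which is surjective if and only if $T$ tiles no torus.
By Theorem \ref{thm:GK} this suffices.
Name the right, left, top and bottom sides of a tile $1^+,1^-,2^+,2^-$.

{\bf Step I.} \emph{Drawings.}
A \define{site} is an element of $G\times\{1,\dots,20\}$.
A \define{drawing} declares each site to be empty, a \define{node}, or an \define{$i$-wire} for some $i\in\{1,2\}$.
A node has four ports $1^\pm,2^\pm$, coloured like the sides of a tile of $T$.
An $i$-wire has two ports $i^\pm$, which carry the same colour from those of $T$.
Each port of a site over $g$ holds a letter $s\in S$ and an index $j\le20$, and so points to the site $(gs,j)$.
Finally, each non-empty site carries a \define{mark} in $\Z/2\Z$.
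Thus a drawing is an arbitrary element of $A_0^G$, for a suitable finite alphabet $A_0$.

An $i^+$ port and an $i^-$ port are \define{joined} if they have the same colour and point to each other's sites by mutually inverse letters.
The joined pairs are the edges of a graph on the non-empty sites.
A site is \define{defective} if one of its ports is not joined.
We write $\sigma_iv$ for the site joined to the port $i^+$ of $v$.

Consider a finite component with no defective site.
In it, $\sigma_i$ permutes the set of nodes and $i$-wires.
Suppose that it contains a node.
Then every cycle of $\sigma_i$ contains a node, since a cycle of wires would be an entire component.
For a node $v$, let $e_iv$ be the first node in the sequence $\sigma_iv,\sigma_i^2v,\dots$.
This defines permutations $e_1,e_2$ of the nodes.
Call a component \define{genuine} if it is finite, has no defective site, contains a node, and satisfies $e_1e_2=e_2e_1$.

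We claim that some drawing has a genuine component if and only if $T$ tiles a torus.
Given a node $v$ of a genuine component, place the tile of $e_1^ae_2^bv$ at $(a,b)\in\Z^2$.
The colours match, and the tiling is periodic in both directions.

Conversely, if $T$ tiles a torus, then it tiles $(\Z/2m\Z)^2$ for some $m\ge2$.
Apply $a\mapsto\min\{a,2m-a\}$, for $0\le a<2m$, in each coordinate.
This gives a map $\varphi$ from the torus to the grid $\{0,\dots,m\}^2$, which sends edges to edges and is at most $4$-to-$1$ on vertices.
By (V2) there are disjoint connected sets $V_z\subset G$, indexed by the vertices of the grid, such that $V_z$ and $V_{z'}$ are adjacent whenever $z$ and $z'$ are.
Choose $g_z\in V_z$.

Represent each vertex $v$ of the torus by a node over $g_{\varphi(v)}$, carrying its tile.
Represent each edge $vv'$ by wires along a simple path from $g_{\varphi(v)}$ to $g_{\varphi(v')}$ inside $V_{\varphi(v)}\cup V_{\varphi(v')}$.
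An element of $G$ is used by at most $4$ nodes and $16$ wires, so these can be given distinct sites.
They form a genuine component, which proves the claim.

{\bf Step II.} \emph{Witnesses.}
A \define{witness} for a drawing assigns a bit to each port and a \define{tag} to each non-empty site $v$.
A tag is either $*$ or a triple of bits $(\alpha_0(v),\alpha_1(v),\alpha_2(v))$.
We require:
\begin{itemize}
\item[(W1)] A non-defective $i$-wire $v$ has the same tag as $\sigma_iv$. No node has tag $*$.
\item[(W2)] If $v$ is a non-defective node and $i\in\{1,2\}$, then the tag of $\sigma_iv$ is not $*$, and $\alpha_i(v)=\alpha_0(\sigma_iv)$.
\end{itemize}
Call $v$ \define{excused} if it is defective, or has tag $*$, or is a non-defective node with $\alpha_2(\sigma_1v)\ne\alpha_1(\sigma_2v)$.
The last requirement is:
\begin{itemize}
\item[(W3)] Joined ports have equal bits. At each non-empty site which is not excused, the bits of the ports add up to the mark, modulo $2$.
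\end{itemize}
These are local conditions on a configuration over a finite alphabet $C$.

Suppose that $T$ tiles a torus.
Take a drawing with a genuine component in which exactly one mark is $1$.
We show that it has no witness.
By (W1), no site of the component has tag $*$, and $\sigma_iv$ has the same tag as $e_iv$ for each node $v$.
By (W2),
\begin{equation}\label{eq:tags}
\alpha_2(\sigma_1v)=\alpha_0(e_2e_1v)\qquad\text{and}\qquad\alpha_1(\sigma_2v)=\alpha_0(e_1e_2v).
\end{equation}
So no site of the component is excused.
Summing (W3) over the component counts each edge twice and gives $0=1$, a contradiction.

Now suppose that $T$ tiles no torus.
We show that every drawing has a witness, working in each component separately.
No component is genuine, so there are three cases.

{\bf Case I.} The component is infinite or has a defective site.
Give all its sites the tag $(0,0,0)$.

{\bf Case II.} It is finite, with no defective site and no node.
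Give all its sites the tag $*$.

{\bf Case III.} It is finite, with no defective site, and $e_1e_2v\ne e_2e_1v$ for some node $v$.
On the nodes, let $\alpha_0$ be the indicator of $e_1e_2v$, and let $\alpha_i=\alpha_0\circ e_i$ for $i=1,2$.
Give each wire the tag of the next node along it.
By \eqref{eq:tags}, $v$ is excused.

In all cases (W1) and (W2) hold, and each finite component contains an excused site $v_0$.
In such a component, choose a path to $v_0$ from every site with mark $1$, and add these paths modulo $2$.
The resulting bits satisfy (W3).
In an infinite component, the same construction satisfies (W3) at any prescribed finite set of sites, by starting paths only in this set and taking $v_0$ outside it.
Compactness then gives bits satisfying (W3) everywhere.

{\bf Step III.} \emph{The automaton.}
Let $B=A_0\cup\{\sharp\}$.
Read a configuration in $B^G$ as a drawing, with the new symbol $\sharp$ standing for $20$ empty sites.
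Define $\Theta:(B\times C)^G\to B^G$ by
$$ \Theta(a,w)(g)=\begin{cases}
a(g) & \text{if $w$ satisfies (W1)--(W3) for $a$ at all sites over $g$},\\
\sharp & \text{otherwise}.
\end{cases} $$
If $T$ tiles no torus, then each $a\in B^G$ has a witness $w$, and $\Theta(a,w)=a$.
If $T$ tiles a torus, let $a\in A_0^G$ be a drawing with no witness.
Since $\sharp$ does not occur in $a$, the equation $\Theta(a',w)=a$ would force $a'=a$ and make $w$ a witness for $a$.
So $a$ is a Garden of Eden.
This proves the first assertion of the theorem.

Finally, let $G$ be non-amenable.
Apply Lemma \ref{lem:compress} with $2^{k-1}\ge|C|$.
Composing $\Phi^*$ with a surjection $U^k\to C\times U$ gives a surjective cellular automaton $\Psi:U^G\to(C\times U)^G$.
The composition
$$ (B\times U)^G\xrightarrow{\ \mathrm{id}\times\Psi\ }(B\times C\times U)^G\xrightarrow{\ \Theta\times\mathrm{id}\ }(B\times U)^G $$
is a cellular automaton with a single alphabet, and it is surjective if and only if $\Theta$ is.
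\end{proof}

\end{document}
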